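\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ad}{\mathbb A}
\newcommand{\sU}{\mathcal U}
\newcommand{\sR}{\mathcal R}
\newcommand{\sN}{\mathcal N}
\newcommand{\sG}{\mathcal G}
\newcommand{\bc}{\mathbf c}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}

\title{Cubic surfaces satisfying the integral Hasse principle}
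\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the integral Hasse principle for almost all of the affine diagonal cubic surfaces $a_1u_1^3+a_2u_2^3+a_3u_3^3=a_0m^3$, as $m$ runs over the integers or the primes, provided that these surfaces contain a rational line. The integral points can be placed in any fixed admissible congruence class and real region, and we bound their number from below with the exponent predicted by Manin's conjecture. In particular, almost every cube is a sum of three coprime positive cubes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the existence of integral points on affine diagonal cubic surfaces, of which the sum of three cubes problem is the best known case. The obstructions are well understood. Colliot-Th\'el\`ene and Wittenberg \cite{CTW12} showed that sums of three cubes have no Brauer--Manin obstruction to the integral Hasse principle. Lyczak, Mitankin and Uppal \cite{LMU23} computed the Brauer group of every such surface and showed that this obstruction does occur, though rarely. These results do not produce integral points when the obstruction vanishes. Our purpose is to produce them, unconditionally, in a natural class of families.

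Fix non-zero integers $a_0,a_1,a_2,a_3$. For an integer $m\ge1$ let $\sU_m$ be the affine scheme over $\ZZ$ given by
\[
\sU_m:\quad a_1u_1^3+a_2u_2^3+a_3u_3^3=a_0m^3,
\]
and let $U$ be the generic fibre of $\sU_1$. These families are singled out by \cite{LMU23}. By the proof of \cite[Thm.~1.2]{LMU23}, if $a_1a_2a_3\not\equiv2\bmod\QQ^{*3}$, then integral strong approximation can hold only when the constant term is a cube away from the primes dividing $3a_1a_2a_3$.

We assume throughout that $U$ \emph{contains a line defined over $\QQ$}. After permuting $u_1,u_2,u_3$, this means that
\[
a_2/a_1\in\QQ^{*3}\quad\text{and}\quad a_3/a_0\in\QQ^{*3}.
\]
Put $\rho=3$ if $a_1/a_0\in\QQ^{*3}$ and $\rho=2$ otherwise. This is the rank of $\Pic U$. Write $\sU_m(\Ad_\ZZ)=\sU_m(\RR)\times\prod_p\sU_m(\ZZ_p)$. An integral or adelic point is \emph{primitive} if no prime divides all of $m,u_1,u_2,u_3$.

\subsection*{Main results}
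Fix an integer $q\ge1$ and a non-empty open set $\sR\subset U(\RR)$. For $P\in\sU_m(\Ad_\ZZ)$ let
\[
N_m(P)=\#\left\{u\in\sU_m(\ZZ)\ :\
\begin{aligned}&u\equiv P\bmod q,\quad u/m\in\sR,\\ &u\text{ is primitive if }P\text{ is}\end{aligned}\right\}.
\]
``Almost all'' refers to natural density, taken relative to the primes in statements about primes.

\begin{theorem}\label{thm:HP}
For almost all integers $m$, and for almost all primes $m$, we have $N_m(P)\ge1$ for every $P\in\sU_m(\Ad_\ZZ)$. In particular, $\sU_m$ satisfies the integral Hasse principle for these $m$.
\end{theorem}

For example, $8u_1^3+27u_2^3+125u_3^3=m^3$ is everywhere locally soluble, and none of its lines has an integral point when $\gcd(m,30)=1$. By Theorem~\ref{thm:HP} it is soluble in positive integers for almost all $m$. Our next result counts the points.

\begin{theorem}\label{thm:count}
For every $\varepsilon>0$ there is $c>0$ such that, for all $m$ outside a set of upper density at most $\varepsilon$,
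\[
N_m(P)\ge c(\log m)^{\rho}\quad\text{for every }P\in\sU_m(\Ad_\ZZ).
\]
\end{theorem}

If $\sR$ is bounded and avoids the lines of $U$, then Manin's conjecture for the projective surface predicts $O((\log m)^\rho)$ primitive points with $u/m\in\sR$, on average over $m$. The exponent should therefore be best possible. Taking $P=(1,-1,m)$ on the Fermat surface gives the following.

\begin{corollary}
For almost all integers $m$, and for almost all primes $m$, there are positive integers $x,y,z$ with $\gcd(x,y,z)=1$ and $x^3+y^3+z^3=m^3$. Outside a set of integers of upper density at most $\varepsilon$, there are $\gg_\varepsilon(\log m)^3$ such triples.
\end{corollary}

Applying Theorem~\ref{thm:HP} to $pP\in\sU_p(\Ad_\ZZ)$ gives a statement about a single surface.

\begin{corollary}
For almost all primes $p$, every $P\in\sU_1(\Ad_\ZZ)$ is congruent modulo $q$ to a point of $\sU_1(\ZZ[1/p])$.
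\end{corollary}

These results fall short of the full problem in two ways. The rational line is essential, so we say nothing about $x^3+y^3+z^3=k$ when $k$ is not a cube. Also, the exceptional set depends on $q$, so we do not prove strong approximation at all levels for any one surface.

\subsection*{Integral points in families}
Ghosh and Sarnak \cite{GS22} proved the integral Hasse principle for almost all Markoff surfaces, by computing the variance of a sum of representation numbers of binary quadratic forms. We borrow this strategy. Their boundary is a triangle of lines, whereas ours is a smooth cubic curve. The analogous programme for sums of three cubes is due to Diaconu \cite{Dia19} and Wang \cite{Wan21}, and it is conditional. Harpaz \cite{Har19} treated certain other log K3 surfaces by descent. We know of no earlier unconditional density one theorem for diagonal cubic surfaces, apart from families with explicit solutions.

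For surfaces with a line, Beukers \cite{Beu99} and Coccia \cite{Coc19} use Pell equations to generate many integral points from known ones. This requires a starting point and does not reach prescribed congruence classes. Browning and Wilsch \cite{BW24} give conjectural counts, including for $x^3+y^3+z^3=1$ and $x^3+ky^3+kz^3=1$, both of which satisfy our hypothesis.

Summing over conics of small height gives the lower bound in Manin's conjecture for these surfaces. This is due to Sofos \cite{Sof14} for the Fermat surface and to Frei, Loughran and Sofos \cite{FLS18} in general. It amounts to a first moment over $m$. Our task is to show that the points are spread over almost all denominators, although the denominators on any one of our conics have density zero.

\subsection*{Outline of the paper}
Section~\ref{sec:conics} parametrises the conics. Section~\ref{sec:family} reduces the theorems to Proposition~\ref{prop:main} and builds a family of conics adapted to the local conditions. Section~\ref{sec:typical} describes a typical member of this family, and section~\ref{sec:moments} computes moments using Hecke $L$-functions. The proof is completed in section~\ref{sec:lower}.

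\subsection*{Notation}
We fix a primitive cube root of unity $\omega$. The letter $p$ denotes a prime, $\tau$ is the divisor function and $\varphi$ is Euler's function. We write $\Nm$, $\Tr$ and a bar for the norm, trace and conjugation of a quadratic algebra. For a ring $R$, the symbol $R[\omega]$ means $R\otimes\ZZ[\omega]$.

\section{Conics on diagonal cubic surfaces}\label{sec:conics}

In this section we put the Euler--Binet parametrisation \cite[\S13.7]{HW08} in a form which exhibits the conics. Let $C\subset\Ad^4$ be the cone $a_1x_1^3+a_2x_2^3+a_3x_3^3=a_0x_0^3$. Put $a=a_1$, $b=a_0$ and
\[
(y_0,y_1,y_2,y_3)=\bigl(x_0,\ x_1,\ (a_2/a_1)^{1/3}x_2,\ -(a_3/a_0)^{1/3}x_3\bigr).
\]
Then $C$ is given by $a(y_1^3+y_2^3)=b(y_0^3+y_3^3)$. For $\alpha,\beta,\mu\in R[\omega]$ let
\begin{gather*}
A=\Nm\alpha,\qquad B=\Nm\beta,\qquad G=G(\mu)=aA\alpha\mu-bB\bar\beta\bar\mu,\\
f=a^2A^3-b^2B^3,\qquad \Delta=3B(4a^2A^3-b^2B^3),\qquad N=Af\Delta .
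\end{gather*}
Define $\Phi(\alpha,\beta,\mu)=(y_0,y_1,y_2,y_3)$ by
\begin{equation}\label{eq:Phi}
y_1+\omega y_2=-(1-\omega)\alpha\mu\bar G,\qquad y_0+\omega y_3=(1-\omega)\beta\mu G.
\end{equation}
With $\nu_0=\Nm\mu$ and $\nu=\nu_1+\omega\nu_2=(1-\omega)\alpha\beta\mu^2$, this reads
\begin{equation}\label{eq:linear}
\begin{aligned}
y_0&=aA\nu_1-bB^2\nu_0,&\qquad y_1&=bB\nu_1-aA^2\nu_0,\\
y_3&=aA\nu_2+bB^2\nu_0,& y_2&=bB\nu_2+aA^2\nu_0.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:Phi}
The map $\Phi$ takes values in $C$ and is homogeneous of degree $4$ in $(\alpha,\beta)$. Moreover:
\begin{enumerate}
\item Over a field in which $6abABf\ne0$, the linear map \eqref{eq:linear} is injective, and $\mu\mapsto\Phi(\alpha,\beta,\mu)$ embeds $\PP^1$ in $\PP^3$ as a conic depending only on $(A,B)$.
\item The linear map $\mu\mapsto G(\mu)$ has determinant $f$. The quadratic form
\[
y_0=-aA\Tr(\omega\alpha\beta\mu^2)-bB^2\Nm\mu
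\]
has discriminant $\Delta$ in the basis $1,\omega$.
\item If $\Nm\alpha'=A$, $\Nm\beta'=B$ and $\alpha'\beta'=\alpha\beta\kappa/\bar\kappa$, then
\[
\Phi(\alpha,\beta,\kappa\mu)=\Nm(\kappa)\,\Phi(\alpha',\beta',\mu).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sqrt{-3}=\omega-\omega^2$. If $x+\omega y=(1-\omega)\eta$, then $x^3+y^3=-3\Nm(\eta)\Tr(\sqrt{-3}\,\eta)$. Since $\Tr(\sqrt{-3}\,\bar\eta)=-\Tr(\sqrt{-3}\,\eta)$, we find
\[
a(y_1^3+y_2^3)-b(y_0^3+y_3^3)=3\Nm(\mu G)\Tr(\sqrt{-3}\,G\bar G)=0.
\]
The map $(\nu_1,\nu_0)\mapsto(y_0,y_1)$ has determinant $-f$. The map $\mu\mapsto(\nu_0,\nu_1,\nu_2)$ is a Veronese embedding onto $\Nm\nu=3AB\nu_0^2$. This gives (1).

The map $\mu\mapsto\gamma\mu+\gamma'\bar\mu$ has determinant $\Nm\gamma-\Nm\gamma'$, and the form $\Tr(\gamma\mu^2)+c\Nm\mu$ has discriminant $3(4\Nm\gamma-c^2)$. Together with $\nu_1=-\Tr(\omega\alpha\beta\mu^2)$, this gives (2). Part (3) and the homogeneity follow from \eqref{eq:linear}.
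\end{proof}

\begin{lemma}\label{lem:lift}
Let $v$ be a place of $\QQ$. Every $P\in C(\QQ_v)$ outside a proper closed subcone can be written as $t\,\Phi(\alpha,\beta,1)$, with $t\in\QQ_v^*$ and $N\neq0$. The ratio $A/B$ is a non-constant rational function of $P$.
\end{lemma}

\begin{proof}
Take $\alpha=(y_1+\omega y_2)/(1-\omega)$ and $\beta=-(y_0+\omega y_3)/(1-\omega)$. Then $A/B=b(y_0+y_3)/(a(y_1+y_2))$ is non-constant, so $N\ne0$ outside a proper closed subcone. There $G(1)\ne0$ by Lemma~\ref{lem:Phi}(2). The equation of $C$ says that $G(1)\in\QQ_v$. Hence \eqref{eq:Phi} gives $\Phi(\alpha,\beta,1)=-G(1)P$.
\end{proof}

\section{A family of conics}\label{sec:family}

\subsection{Reduction to a local statement}
Let $z$ be large in terms of $a_0,\dots,a_3$ and let $S$ be the set of primes $p\le z$. In particular, the $x_i$ and $y_i$ differ by $S$-unit factors. We fix the following \emph{local data}:
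\begin{itemize}
\item a positive integer $m_0$ composed of primes in $S$, and $g=(g_p)\in\prod_{p\in S}\ZZ_p^*$;
\item for each $p\in S$, an open set $\Omega_p\subset C(\QQ_p)$ containing a point with $x_0=m_0g_p$.
\end{itemize}
Let $J(n)$ be the number of $x\in C(\QQ)$ with $x_0=m_0n$ and $(x_1,x_2,x_3)/x_0\in\sR$ which lie in $\Omega_p$ for $p\in S$ and are primitive vectors of $\ZZ_p^4$ for $p\notin S$.

\begin{proposition}\label{prop:main}
There exist $c>0$ and a power $W$ of $\prod_{p\in S}p$ with the following properties. Let $\sN$ be the set of squarefree positive integers $n\equiv g\bmod W$.
\begin{enumerate}
\item The $n\in\sN$ with $J(n)<c(\log n)^\rho$ have upper density $O(z^{-1/2})$ in $\sN$.
\item The primes $n\in\sN$ with $J(n)=0$ have upper density $O(z^{-1/2})$ among the primes in $\sN$.
\end{enumerate}
The implied constants depend only on $a_0,\dots,a_3$.
\end{proposition}

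\begin{proof}[Proof of Theorems~\ref{thm:HP} and \ref{thm:count}]
Take $z\ge q$. Write $m=m_0n$, where $m_0$ is composed of primes in $S$ and $n$ is coprime to them. The \emph{type} of an adelic point records its class modulo $q$ and whether it is primitive. There are at most $2q^3$ types. Each defines compact open sets $\Omega_p\subset C(\ZZ_p)$ for $p\in S$, by the congruence and, if required, by primitivity.

Fix $m_0$ and a type. The set of $g$ for which every $\Omega_p$ has a point with $x_0=m_0g_p$ is compact. Cover it by finitely many classes $g\bmod W$ given by Proposition~\ref{prop:main}. Any two such classes are nested or disjoint, so we may take them disjoint. Thus the $n$ which are exceptional in (1), or are not squarefree, have upper density $\ll z^{-1/2}\prod_{p\in S}(1-1/p)$.

We have $\sum_{m_0}1/m_0=\prod_{p\in S}(1-1/p)^{-1}$. Summing over the types and over $m_0\le M_0$ therefore gives an exceptional set of $m$ of upper density $O(q^3z^{-1/2})$. The density of the $m$ with $m_0>M_0$ tends to $0$ as $M_0\to\infty$. Choose $z$ and then $M_0$ large, and take the least of the finitely many constants $c$. Since $\log n\sim\log m$, this proves Theorem~\ref{thm:count}.

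As $\varepsilon$ is arbitrary, Theorem~\ref{thm:HP} follows for integers. For primes we argue in the same way with $m_0=1$ and (2), and let $z\to\infty$.
\end{proof}

The rest of the paper proves Proposition~\ref{prop:main}. Constants in $O$ and $\ll$ depend only on $a_0,\dots,a_3$, and on $\varepsilon$ where it appears. A subscript $*$ allows dependence on $z$, $\sR$, the local data and the choices made below. The symbol $o(1)$ refers to a parameter $T\to\infty$ with all of these fixed.

\subsection{Construction of the family}
Let $\Gamma$ be the finite group of M\"obius transformations of $\PP^1(\mathbb C)$ permuting the four distinct zeros of $\Delta(A,B)$. Choose $P_p\in\Omega_p$ with $x_0=m_0g_p$ for $p\in S$, and $P_\infty\in\{1\}\times\sR$. As $U$ is smooth, we may choose these points outside any given proper closed subcone. By Lemma~\ref{lem:lift} we may thus assume that
\[
P_v=t_v\Phi(\alpha_v,\beta_v,1),\qquad N(\alpha_v,\beta_v)\ne0\qquad(v\in S\cup\{\infty\}),
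\]
and that $A/B$ at $v=\infty$ is fixed by no non-trivial element of $\Gamma$. By homogeneity we may take $\alpha_p,\beta_p\in\ZZ_p[\omega]$.

Let $t\in\QQ^*$ be the $S$-unit with the sign of $t_\infty$ such that $t_p/t\in\ZZ_p^*$ for all $p\in S$. Suppose that $d\ge1$ is coprime to $S$ and that $dt_3/t\equiv1\bmod3$. Then for each $p\in S$ we can choose $\kappa_p=\kappa_p(d)\in\ZZ_p[\omega]^*$ of norm $dt_p/t$. By Lemma~\ref{lem:Phi}(3),
\begin{equation}\label{eq:local}
\frac td\,\Phi(\alpha_p,\ \beta_p\bar\kappa_p/\kappa_p,\ \kappa_p)=P_p.
\end{equation}

For squarefree $d$ coprime to $S$, let $h(d)$ be the proportion of pairs $(\alpha,\beta)$ modulo $d$ with $d\mid f$ and $\gcd(d,AB)=1$. Fix a large integer $e$ and a small box $\mathcal B\subset\RR[\omega]^2$ around $(\alpha_\infty,\beta_\infty)$.

\begin{definition}
A \emph{parameter} is a tuple $\bc=(H,d,\alpha,\beta)$ such that
\begin{itemize}
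\item $H$ is a power of $2$ in $[T,T^2]$;
\item $d\le T^{1/100}$ is squarefree and coprime to $S$, with $h(d)>0$ and $dt_3/t\equiv1\bmod3$;
\item $(\alpha,\beta)\in\ZZ[\omega]^2\cap H\mathcal B$, with $d\mid f$ and $\gcd(d,AB)=1$;
\item $(\alpha,\beta)\equiv(\alpha_p,\beta_p\bar\kappa_p/\kappa_p)\bmod p^e$ for all $p\in S$.
\end{itemize}
We put $\Phi_\bc(\mu)=(t/d)\Phi(\alpha,\beta,\mu)$ and write its $x_0$-coordinate as $m_0Q_\bc(\mu)$.
\end{definition}

For $e$ large, the valuations of $A$, $B$ and $\Delta$ at $p\in S$ do not depend on $\bc$. For $\mathcal B$ small, we have $A,B\asymp_*H^2$, $|\Delta|\asymp_*H^8$, $0<|N|\ll_*T^{32}$ and $Q_\bc(1)\asymp_*H^4/d$ with $Q_\bc(1)>0$. Also $A/B$ lies in an interval $I$ with $\gamma I\cap I=\emptyset$ for all $\gamma\in\Gamma\setminus\{1\}$.

We choose $\bc$ at random as follows. Take $H$ uniformly, take $d$ with probability proportional to $h(d)$, and then take $(\alpha,\beta)$ uniformly. We write $\Prob$ and $\Ex$ for probability and expectation.

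\begin{lemma}\label{lem:measure}
The following hold for large $T$.
\begin{enumerate}
\item Each parameter has $\Prob(\bc)\asymp_*H^{-4}(\log T)^{-\rho}$.
\item An event which for each $H$ involves $O_*(H^4T^{-\eta})$ pairs $(\alpha,\beta)$ has probability $O_*(T^{1/50-\eta})$.
\item If $k\le T^{1/4}$ is squarefree and coprime to $S$, then
\[
\Prob(k\mid N)\ll\frac{\tau(k)^{O(1)}}k,\qquad
\Ex\leg\Delta k\ll\frac{\tau(k)^{O(1)}}{k^{1/2}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $h$ is multiplicative, and the norm is equidistributed on the units modulo $p\notin S$. So $h(p)=\varrho(p)(p^{-1}+O(p^{-2}))$, where $\varrho(p)$ counts the roots of $a^2X^3-b^2$ modulo $p$. In particular $h(d)\ge d^{-2}$ if $h(d)>0$.

Up to a factor holomorphic in $\Re s>-1/2$, the series $\sum h(d)d^{-s}$ is the zeta function of $\QQ[X]/(a^2X^3-b^2)$ at $1+s$. It has a pole of order $\rho-1$ at $s=0$. Its twist by the non-trivial character modulo $3$ has a pole of order at most $\rho-2$. Hence $\sum_{d\le T^{1/100}}h(d)\asymp_*(\log T)^{\rho-1}$, and each non-zero class modulo $3$ carries asymptotically half of this sum. It follows that $\Prob(k\mid d)\le3h(k)$.

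Given $H$ and $d$, lattice point counting gives $\asymp_*H^4h(d)$ pairs $(\alpha,\beta)$. This proves (1) and (2). The same count shows that these pairs are equidistributed modulo $k'=k/\gcd(k,d)$, with relative error $O_*(T^{-1/2})$.

Modulo $p\notin S$, the polynomial $N$ is non-zero of degree $16$, so it vanishes with probability at most $16/p$. The mean of $\leg\Delta p$ is $O(p^{-1/2})$, by Hasse's bound for $Y^2=3(4a^2X^3-b^2)$. Given $d$, the bounds in (3) therefore hold with $k'$ in place of $k$. Averaging over $d$ and using $\Prob(k_1\mid d)\le3h(k_1)$ for $k_1\mid k$ proves (3).
\end{proof}

\section{Typical members of the family}\label{sec:typical}

We now discard a small proportion of the parameters and attach a counting function to each remaining one. Quantities associated with a second parameter $\bc'$ carry a dash.

\subsection{Good parameters}
Write $\Delta=\Delta_0j^2$ with $\Delta_0$ squarefree and $j\geq1$.

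\begin{definition}
A parameter $\bc$ is \emph{good} if
\begin{enumerate}
\item[(G1)] no $p\notin S$ divides $\beta$ or $\gcd(A,B)$;
\item[(G2)] $j\le T^{1/20}$;
\item[(G3)] every $\bc'$ satisfying (G1), (G2) and $\Delta_0'=\Delta_0$ has $(A',B')=(A,B)$;
\item[(G4)] $\sum_{p\mid N,\ p>z}1/p\le z^{-1/2}$ and $\sum_{z<p\le\log T}\leg\Delta p/p\le1$.
\end{enumerate}
\end{definition}

We use the following theorem of Heath-Brown \cite[Thm.~10]{HB02}. A smooth quartic surface in $\PP^3_\QQ$ has $O_\varepsilon(Y^{16/9+\varepsilon})$ rational points of height at most $Y$ outside its lines, uniformly in the surface.

\begin{lemma}\label{lem:good}
A parameter is good with probability $1-O(z^{-1/2})-o(1)$.
\end{lemma}

\begin{proof}
By the equidistribution above, a prime $z<p\le T^{1/4}$ violates (G1) with probability $O(p^{-2})$. Any prime $p$ violates it for $O_*(H^4/p^2)$ pairs $(\alpha,\beta)$, because $\alpha\beta\ne0$. The primes $p>T^{1/4}$ are thus negligible by Lemma~\ref{lem:measure}(2).

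By Lemma~\ref{lem:measure}(3), the first sum in (G4) has mean $O(1/z)+o(1)$ and the second has mean square $O(1/z)$. Markov's inequality then deals with (G4).

Assume (G1) from now on. Then $\gcd(A,B)$ does not depend on $\bc$. Each $(A,B)$ comes from $O_*(T^\varepsilon)$ pairs $(\alpha,\beta)$.

If (G2) fails, there is $k\gg_*T^{1/40}$ coprime to $S$ such that $k^2$ divides $B$ or $4a^2A^3-b^2B^3$. In particular $k\ll_*H^3$. As in \cite{Gre92}, the pair $(A,B)/\gcd(A,B)$ then lies on one of $O(k^\varepsilon)$ lattices of determinant $k^2$. Each contains $O_*(1+H^4/k^2)$ primitive vectors of size $O_*(H^2)$. Summing over $k$ gives $O_*(H^4T^{-1/40+\varepsilon})$ pairs, an event of probability $o(1)$.

If (G2) holds and (G3) fails, then $(A:B:A':B')$ lies on the smooth quartic surface
\[
j'^2\Delta(A,B)=j^2\Delta(A',B')
\]
and has height $O_*(H^2T^{1/40})$. Since $\Delta$ has distinct zeros, a line on this surface either lies in $\Delta=0$ or is the graph of a linear map inducing an element of $\Gamma$. If our point lay on a line, the choice of $I$ would force $A/B=A'/B'$, and hence $(A,B)=(A',B')$. So it lies on no line. Summing Heath-Brown's bound over $j,j'$ leaves
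\[
\ll_*T^{1/10}(H^2T^{1/40})^{16/9+\varepsilon}\ll_*H^4T^{-1/4}
\]
possibilities for $(A,B)$. This too has probability $o(1)$.
\end{proof}

For good $\bc$ and large $T$, the field $F=\QQ(\sqrt\Delta)$ is quadratic and is ramified at some prime outside $S$, by (G2). Let $\chi$ be its quadratic character. For two parameters, let $D$ be the product of the primes $p\notin S$ dividing both $N$ and $N'$. We write $L_S$ for an $L$-function with its Euler factors at $S$ removed.

\begin{lemma}\label{lem:pairs}
Let $\bc,\bc'$ be independent, and let $\mathbf 1$ be the indicator of the event that both are good and $F\ne F'$. Then
\[
\Ex\bigl[\mathbf 1\cdot\tau(D)^2L_S(1,\chi\chi')\bigr]\le1+O(z^{-1/2})+o(1).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:D}
\Ex\,\tau(D)^4\le1+O(1/z)+o(1).
\end{equation}
For $D\le T^{1/4}$, use $\tau(D)^4\le\sum_{k\mid D}\tau(k)^4$ and $\Prob(k\mid D)\ll\tau(k)^{O(1)}k^{-2}$. If $D>T^{1/4}$, then $D$ has a divisor in $(T^{1/8},T^{1/4}]$ or a prime factor $p>T^{1/8}$. The first event has probability $O(T^{-1/9})$. For the second, fix $\bc$. There are $O_*(1)$ possible primes $p$, and each divides $N'$ for $O_*(H'^4T^{-1/8})$ pairs $(\alpha',\beta')$. So this event has probability $O_*(T^{-1/10})$. Since $\tau(D)\ll_*T^\varepsilon$, we obtain \eqref{eq:D}.

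Next we use \cite[Prop.~2.2]{GS03}. For each $\varepsilon>0$ there is $K$ such that all but $O(Y^\varepsilon)$ primitive characters $\xi$ of conductor at most $Y$ satisfy
\[
L(1,\xi)=(1+o(1))\prod_{p\le(\log Y)^K}(1-\xi(p)/p)^{-1}.
\]
Take $Y=T^{33}$ and $\varepsilon=1/33$, and put $y=(\log Y)^K$. Given $\bc$, an exceptional character determines $F'$, and hence $(A',B')$ by (G3). A given $(A',B')$ has probability $O_*(T^{-3})$. As $\tau(D)^2L_S(1,\chi\chi')\ll_*T^\varepsilon$, the $O(T)$ exceptional characters contribute $o(1)$.

For the other good pairs, (G4) gives
\[
L_S(1,\chi\chi')^2\le\bigl(1+O(z^{-1/2})+o(1)\bigr)\Pi,\qquad
\Pi=\prod_{z<p\le y}\left(1+\frac2p\leg{\Delta\Delta'}p\right).
\]
By independence, $\Ex\,\Pi=\sum_k\tau(k)k^{-1}\bigl(\Ex\leg\Delta k\bigr)^2$, where $k$ runs over the squarefree products of primes in $(z,y]$. The terms $1<k\le T^{1/4}$ contribute $O(1/z)$ by Lemma~\ref{lem:measure}(3). By Rankin's trick the terms $k>T^{1/4}$ contribute $\ll T^{-1/(4\log y)}(\log y)^{O(1)}=o(1)$. The lemma now follows from \eqref{eq:D} and the Cauchy--Schwarz inequality.
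\end{proof}

\subsection{Representation numbers}\label{sec:reps}
Let $\bc$ be good and write $Q=Q_\bc$. The field $F$ acts $\QQ$-linearly on $\QQ(\omega)$ in such a way that $Q(\zeta*\mu)=\Nm(\zeta)Q(\mu)$. Explicitly, if $y_0=c_0X^2+c_1XY+c_2Y^2$ in the basis $1,\omega$, then $\sqrt\Delta$ acts by $\left(\begin{smallmatrix}-c_1&-2c_2\\2c_0&c_1\end{smallmatrix}\right)$. Let $\mathcal O_p=\mathcal O_F\otimes\ZZ_p$. We impose a condition on $\mu$ at each place.

\smallskip\noindent\underline{$p\notin S$.}
Let $\Lambda_p=\{\mu\in\ZZ_p[\omega]:G(\mu)\in d\,\ZZ_p[\omega]\}$. By \eqref{eq:Phi} we have $\Phi_\bc(\Lambda_p)\subset\ZZ_p^4$. We claim that $Q$ is primitive on $\Lambda_p$, with discriminant $\Delta$ times the square of a unit.

If $p\nmid d$, then $y_0$ vanishes identically modulo $p$ only if $p\mid B$ and $p\mid A\alpha\beta$, which (G1) excludes. If $p\mid d$, then $G$ has rank one modulo $p$. So $\Lambda_p$ has index $p$, and $y_0/p$ has discriminant $\Delta\equiv9b^2B^4\not\equiv0\bmod p$ on $\Lambda_p$. This proves the claim.

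It follows that $\Lambda_p=\ZZ_p[\sqrt\Delta]*\mu_p$ for any $\mu_p\in\Lambda_p$ with $Q(\mu_p)\in\ZZ_p^*$. We take $\mu_p=1$ for all but finitely many $p$, and put $K_p=\ZZ_p[\sqrt\Delta]^*$.

\smallskip\noindent\underline{$p\in S$.}
By \eqref{eq:local}, $\Phi_\bc(\kappa_p)\to P_p$ as $e\to\infty$, uniformly in $\bc$. Multiplying $\kappa_p$ by a scalar close to $1$ gives $\mu_p$ with $Q(\mu_p)=g_p$. Since $v_p(\Delta)$ is fixed, $\mathcal O_p$ acts by uniformly bounded matrices. So for $e$ and $e_0$ large, independently of $\bc$, every $\mu\in(1+p^{e_0}\mathcal O_p)*\mu_p$ is a unit of $\ZZ_p[\omega]$ with $\Phi_\bc(\mu)\in\Omega_p$.

Choose a power $W$ of $\prod_{p\in S}p$ such that $1+W\ZZ_p\subset(1+p^{e_0}\ZZ_p)^2$ for all $p\in S$. Put
\[
K_p=\{\zeta\in1+p^{e_0}\mathcal O_p:\Nm\zeta\in1+W\ZZ_p\}.
\]
Then $K_p\supset1+W\mathcal O_p$ and $\Nm K_p=1+W\ZZ_p$.

\smallskip\noindent\underline{$v=\infty$.}
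The identity component of $(F\otimes\RR)^*$ is the product of $\RR_{>0}$ and the group of elements $\zeta(\theta)=\exp(\theta\sqrt\Delta/\sqrt{|\Delta|})$. Here $\theta\in\RR$ if $\Delta>0$, and $\theta\in\RR/2\pi\ZZ$ if $\Delta<0$. The element $\sqrt\Delta/\sqrt{|\Delta|}$ acts by a matrix of size $O_*(1)$. For $\mathcal B$ small we can therefore fix a non-zero smooth function $0\le w\le1$, supported near $0$, such that $\Phi_\bc(\zeta(\theta)*1)\in\RR_{>0}\cdot(\{1\}\times\sR)$ whenever $w(\theta)\ne0$.

\begin{definition}
Let $n$ be squarefree and coprime to $WN$. We put $r_\bc(n)=\sum_\mu w(\theta)$, where $\mu\in\QQ(\omega)$ runs over the solutions of $Q(\mu)=n$ with
\[
\mu\in\Lambda_p\ \ (p\notin S),\qquad\mu\in K_p*\mu_p\ \ (p\in S),\qquad\mu\in\RR_{>0}\,\zeta(\theta)*1 .
\]
For all other $n$ we put $r_\bc(n)=0$.
\end{definition}

Every $\mu$ with non-zero weight lies in $\ZZ[\omega]$, is a unit at $S$, and satisfies
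\begin{equation}\label{eq:size}
|\mu|^2\ll_*n/Q(1)\ll_*nd/H^4.
\end{equation}
The next lemma controls the parameters which share a quadratic field.

\begin{lemma}\label{lem:fibre}
For large $T$ we have $\sum_{\bc\text{ good}}r_\bc(n)\ll_*J(n)$. The part of this sum with a given field $F$ is $O_*(\tau(n))$.
\end{lemma}

\begin{proof}
Let $\mu$ contribute to $r_\bc(n)$ and put $x=\Phi_\bc(\mu)$. Suppose that $p\notin S$ divides $x$. Then $p\mid n$, so $p\nmid N$. Lemma~\ref{lem:Phi}(1) gives $p\mid\mu$, and so $p^2\mid n$, which is impossible. Hence $x$ is counted by $J(n)$.

We next show that $x$ determines $(\bc,\mu)$ up to $O_*(1)$ choices. By \eqref{eq:Phi} it determines $A/B=\Nm(y_1+\omega y_2)/\Nm(y_0+\omega y_3)$. This fixes $(A,B)$ and leaves $O_*(1)$ choices for $H$. By Lemma~\ref{lem:Phi}(1), $x$ then determines $(\nu_0,\nu_1,\nu_2)/d$.

The vector $(\nu_0,\nu_1,\nu_2)$ is primitive at each $p\notin S$. For $p\nmid d$ this holds because $x$ is primitive. For $p\mid d$ we have $p\nmid AB$ and $p^2\nmid dn$, so $p\nmid\mu$ and $p\nmid\nu$. Thus $d$, $\nu_0$ and $\nu$ are determined. Primitivity also gives $\mu=\gcd(\nu,\nu_0)$ away from $S$, which leaves at most six choices for $\mu$. Then $\alpha\beta$ is known, and (G1) leaves $O_*(1)$ choices for $(\alpha,\beta)$. This proves the first assertion.

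Now fix $F$, and hence $(A,B)$ by (G3). For each $p\mid n$, the point $x$ reduces to one of the at most two points of the conic modulo $p$ with $x_0=0$. It suffices to show that these reductions determine $x$.

Let $x'=\Phi_{\bc'}(\mu')$ have the same reductions. By Hilbert's Theorem 90, $\alpha'\beta'=\alpha\beta\kappa/\bar\kappa$ with $\kappa\in\ZZ[\omega]$ divisible by no rational prime. Then $\kappa\mid\sqrt{-3}\,\alpha'\beta'$, so $\Nm\kappa$ divides $3AB$ and is coprime to $n$. By Lemma~\ref{lem:Phi}(1) and (3), the vectors $\mu$ and $\kappa\mu'$ are proportional modulo every $p\mid n$. Hence $n$ divides $\det(\mu,\kappa\mu')$, taken in the basis $1,\omega$. On the other hand, $H'\asymp_*H$ and \eqref{eq:size} give
\[
\det(\mu,\kappa\mu')\ll|\kappa\mu\mu'|\ll_*n(dd')^{1/2}H^{-2}=o(n).
\]
So the determinant vanishes. Then $x$ and $x'$ are proportional with the same $x_0$, and $x=x'$.
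\end{proof}

\section{Moments}\label{sec:moments}

In this section we estimate the first two moments of $r_\bc$. All parameters are good. The standard properties of Hecke $L$-functions that we use can be found in \cite[Ch.~5]{IK04}.

\subsection{Hecke characters}
Consider the compact one-dimensional group
\[
\sG=F^*\backslash\Ad_F^*\big/\RR_{>0}\prod_pK_p.
\]
The map $\theta\mapsto\zeta(\theta)$ covers its identity component, and we give $\sG$ the Haar measure which is locally $d\theta$. A character $\psi$ of $\sG$ is a unitary Hecke character of conductor dividing $WN$. Define $t_\psi$ by $\psi(\zeta(\theta))=e^{it_\psi\theta}$. Let $\lambda_\psi(n)=\sum_{\Nm\mathfrak a=n}\psi(\mathfrak a)$ if $n$ is squarefree and coprime to $WN$, and let $\lambda_\psi(n)=0$ otherwise.

\begin{lemma}\label{lem:expand}
We have $r_\bc(n)=v_\bc^{-1}\sum_\psi c_\psi\lambda_\psi(n)$, where $v_\bc\asymp_*H^4L(1,\chi)$, $c_1=1$ and $|c_\psi|\le1$. For each fixed $K$ we have $\sum_\psi|c_\psi|(1+|t_\psi|)^K\ll_{*,K}T^{O(1)}$.
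\end{lemma}

\begin{proof}
Identify $F$ with $\QQ(\omega)$ by $\zeta\mapsto\zeta*1$. The $\mu_p$ then form a finite idele $\boldsymbol\mu$. A vector $\mu$ counted by $r_\bc(n)$ lies in $K_p\mu_p$ for all $p\mid WN$. So $\mu\boldsymbol\mu^{-1}$ defines an integral ideal $\mathfrak a$ of norm $n$, and $[\boldsymbol\mu][\mathfrak a][\zeta(\theta)]=1$ in $\sG$.

Conversely, each pair $(\mathfrak a,\theta)$ with $\Nm\mathfrak a=n$ satisfying this relation comes from some such $\mu$. This $\mu$ is unique, since $F^*\cap\RR_{>0}\prod_p\mathcal O_p^*=\{1\}$. Hence
\[
r_\bc(n)=\sum_{\Nm\mathfrak a=n}\Psi\bigl([\boldsymbol\mu]^{-1}[\mathfrak a]^{-1}\bigr),\qquad
\Psi(\gamma)=\sum_{[\zeta(\theta)]=\gamma}w(\theta).
\]
The Fourier expansion of $\Psi$ gives the stated formula, with $v_\bc=\operatorname{vol}(\sG)/\widehat w(0)$ and $|c_\psi|=|\widehat w(t_\psi)|/\widehat w(0)$. By the class number formula and (G4),
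\[
\operatorname{vol}(\sG)\asymp|\operatorname{disc}F|^{1/2}L(1,\chi)\prod_p[\mathcal O_p^*:K_p]\asymp_*|\Delta|^{1/2}L(1,\chi).
\]
Finally, there are $O_*(T^{O(1)}(1+Y))$ characters with $|t_\psi|\le Y$, and $\widehat w$ decays rapidly.
\end{proof}

Suppose that $F\ne F'$, and let $E=FF'$. For characters $\psi$ of $\sG$ and $\psi'$ of $\sG'$, put $\Xi=(\psi\circ\Nm_{E/F})(\psi'\circ\Nm_{E/F'})$. Then
\begin{equation}\label{eq:RS}
\lambda_\psi(p)\lambda_{\psi'}(p)=\sum_{\Nm\mathfrak P=p}\Xi(\mathfrak P)\qquad(p\nmid WNN').
\end{equation}
Since $\Xi$ is trivial on $\RR_{>0}$, the function $L(s,\Xi)$ is entire unless $\Xi=1$.

\begin{lemma}\label{lem:poles}
There are at most $\varphi(W)\tau(D)^2$ pairs $(\psi,\psi')$ with $\Xi=1$.
\end{lemma}

\begin{proof}
These pairs form a group. Let $\iota$ generate $\operatorname{Gal}(E/F')$. If $\Xi=1$, then $\psi\circ\Nm_{E/F}$ is $\iota$-invariant. So $\psi^\iota/\psi$ is trivial or is the quadratic character of $E/F$. If $D=1$, the second case cannot occur. Indeed, $F'$ is ramified at some $p\notin S$, and then $p\nmid N$, so that $E/F$ is ramified above $p$ while $\psi$ is not. The subgroup on which $\psi^\iota=\psi$ thus has index at most $\tau(D)$.

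On this subgroup, Hilbert's Theorem 90 for idele classes gives $\psi=\xi\circ\Nm_{F/\QQ}$ for a Dirichlet character $\xi$. The character $\psi'\cdot(\xi\circ\Nm_{F'/\QQ})$ is trivial on norms from $E$, so it equals $1$ or $\chi\circ\Nm_{F'/\QQ}$. Replacing $\xi$ by $\xi\chi$ if necessary, we obtain $\psi'=\xi^{-1}\circ\Nm_{F'/\QQ}$.

Thus $\xi$ determines the pair, and it is trivial on $\Nm K_p$ and $\Nm K_p'$ for all $p$. These two groups equal $1+W\ZZ_p$ if $p\in S$. They contain the squares of units if $p\mid D$. For any other $p$, one of them is $\ZZ_p^*$. So there are at most $\varphi(W)\tau(D)$ choices for $\xi$.
\end{proof}

\subsection{Averages over $n$}
Fix a smooth function $V\ge0$ which is supported in $[1/2,3]$ and equals $1$ on $[1,2]$. For a function $r$ on $\sN$ put
\[
\langle r\rangle=\sum_{n\in\sN}r(n)V(n/M)\Big/\sum_{n\in\sN}V(n/M).
\]
Note that $r_\bc$ is supported on $\sN$, because $Q(K_p*\mu_p)=g_p(1+W\ZZ_p)$ for $p\in S$.

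\begin{proposition}\label{prop:moments}
Let $T=M^\delta$, where $\delta>0$ is a small absolute constant. There are numbers $\sigma_\bc\asymp_*H^{-4}$ such that, uniformly in $\bc$ and $\bc'$,
\begin{enumerate}
\item $\langle r_\bc\rangle=(1+o(1))\sigma_\bc$;
\item $\langle r_\bc r_{\bc'}\rangle\le\sigma_\bc\sigma_{\bc'}\bigl((1+O(z^{-1/2}))\,\tau(D)^2L_S(1,\chi\chi')+o(1)\bigr)$ if $F\ne F'$;
\item $\langle\tau r_\bc\rangle=o\bigl(\sigma_\bc(\log M)^2\bigr)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:RS}, the Dirichlet series of $\lambda_\psi$, $\lambda_\psi\lambda_{\psi'}$ and $\tau\lambda_\psi$ equal $L(s,\psi)$, $L(s,\Xi)$ and $L(s,\psi)^2$ respectively, up to factors which are holomorphic and $O_*(T^{O(1)})$ in $\Re s\ge3/4$. Apply Mellin inversion and move the contour to $\Re s=3/4$. By the convexity bound and Lemma~\ref{lem:expand}, the new integrals contribute $O_*(M^{-1/4}T^{O(1)})$ to each average. This is negligible for small $\delta$. Only the terms with $\psi=1$, or with $\Xi=1$, remain.

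Let $Z_0$, $Z$, $Z'$ and $Z''$ be the residues at $s=1$ of the Dirichlet series of the squarefree integers coprime to $W$, of $\lambda_1$, of $\lambda_1'$ and of $\lambda_1\lambda_1'$. We have $\lambda_1(p)=1+\chi(p)$ for $p\nmid WN$. Comparing Euler products and using (G4) shows that, up to factors $1+O(z^{-1/2})$,
\[
\frac Z{Z_0}=L_S(1,\chi),\qquad\frac{Z'}{Z_0}=L_S(1,\chi'),\qquad
\frac{Z''}{Z_0}=L_S(1,\chi)L_S(1,\chi')L_S(1,\chi\chi').
\]
The set $\sN$ has density $Z_0/\varphi(W)$. So (1) holds with $\sigma_\bc=\varphi(W)Z/(v_\bc Z_0)\asymp_*H^{-4}$.

If $\Xi=1$, then $\lambda_\psi\lambda_{\psi'}=\lambda_1\lambda_1'$ by \eqref{eq:RS}. By Lemma~\ref{lem:poles}, the main term in (2) is therefore at most
\[
\varphi(W)\tau(D)^2\cdot\frac{\varphi(W)Z''}{v_\bc v_{\bc'}Z_0}=\sigma_\bc\sigma_{\bc'}\,\tau(D)^2\frac{Z''Z_0}{ZZ'}.
\]
This proves (2).

For (3), recall that $\sum_{l\le Y}(1*\chi)(l)=L(1,\chi)Y+O(|\Delta|Y^{1/2})$ and $L(1,\chi)\gg|\Delta|^{-1/2}$. For small $\delta$ it follows that
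\[
\sum_{n\le3M}\tau(n)\lambda_1(n)\le2\sum_{k\le\sqrt{3M}}\lambda_1(k)\sum_{l\le3M/k}(1*\chi)(l)
\ll ML(1,\chi)\prod_{p\le M}\left(1+\frac{\lambda_1(p)}p\right).
\]
By (G4), the primes $p\le\log T$ contribute $O(\log\log T)$ to the product. The others contribute $O((\log M/\log\log T)^2)$. The product is thus $o((\log M)^2)$, which proves (3).
\end{proof}

\section{Lower bounds}\label{sec:lower}

We now combine the conics and establish Proposition~\ref{prop:main}.

\begin{proof}[Proof of Proposition~\ref{prop:main}(1)]
Take $T=M^\delta$ and put
\[
R(n)=\sum_{\bc\text{ good}}\frac{\Prob(\bc)}{\sigma_\bc}\,r_\bc(n).
\]
By Lemma~\ref{lem:measure}(1), each weight $\Prob(\bc)/\sigma_\bc$ is $O_*((\log M)^{-\rho})$. Lemma~\ref{lem:fibre} therefore gives
\begin{equation}\label{eq:JR}
J(n)\gg_*(\log M)^\rho R(n).
\end{equation}
By Proposition~\ref{prop:moments}(1) and Lemma~\ref{lem:good}, we have $\langle R\rangle=1+O(z^{-1/2})+o(1)$.

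Now expand $R^2$. By Proposition~\ref{prop:moments}(2) and Lemma~\ref{lem:pairs}, the pairs with $F\ne F'$ contribute at most $1+O(z^{-1/2})+o(1)$ to $\langle R^2\rangle$. By Lemma~\ref{lem:fibre} and Proposition~\ref{prop:moments}(3), the pairs with $F=F'$ contribute
\[
\ll_*(\log M)^{-\rho}\langle\tau R\rangle=o\bigl((\log M)^{2-\rho}\bigr)=o(1),
\]
since $\rho\ge2$. Hence
\[
\langle(R-1)^2\rangle\le O(z^{-1/2})+o(1).
\]
For large $M$ we thus have $R(n)\ge1/2$ for all but a proportion $O(z^{-1/2})$ of the $n\in\sN\cap[M,2M]$. In view of \eqref{eq:JR}, summing over dyadic intervals completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}(2)]
This time we fix a large $T$. Let $\langle r\rangle$ denote the limit as $M\to\infty$ of the mean of $r$ over the primes in $\sN\cap[1,M]$.

We use Hecke's prime number theorem. If $\Xi$ is a unitary Hecke character trivial on $\RR_{>0}$, then $\sum_{\Nm\mathfrak P=p}\Xi(\mathfrak P)$ has mean $1$ over the primes if $\Xi=1$, and mean $0$ otherwise. The expansion in Lemma~\ref{lem:expand} converges uniformly on primes. With $\sigma_\bc=\varphi(W)/v_\bc$, equation \eqref{eq:RS} and Lemma~\ref{lem:poles} therefore give
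\[
\langle r_\bc\rangle=\sigma_\bc,\qquad
\langle r_\bc r_{\bc'}\rangle\le\sigma_\bc\sigma_{\bc'}\tau(D)^2\quad(F\ne F').
\]

Define $R$ as before, using these $\sigma_\bc$. Then $\langle R\rangle=1-O(z^{-1/2})-o(1)$. By \eqref{eq:D}, the pairs with $F\ne F'$ contribute at most $1+O(1/z)+o(1)$ to the mean of $R^2$.

Since $L(1,\chi)\ll_*\log T$, the weights $\Prob(\bc)/\sigma_\bc$ are $O_*((\log T)^{1-\rho})$. As $\tau(n)=2$, Lemma~\ref{lem:fibre} shows that the pairs with $F=F'$ contribute $O_*((\log T)^{1-\rho}R(n))=o(R(n))$ to $R(n)^2$.

So for $T$ large enough, the upper mean of $(R-1)^2$ is $O(z^{-1/2})$. Finally, $J(n)=0$ forces $R(n)=0$ by Lemma~\ref{lem:fibre}, and the claim follows.
\end{proof}

\end{document}
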